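\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Complex bounds and local connectivity for primitively renormalizable polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove complex bounds for primitive renormalizations of polynomials with any number of critical points. When the small Julia sets contain all critical values, the bounds depend on the degree alone, and not on the period or the combinatorics. We deduce that a connected polynomial Julia set with only repelling periodic points is locally connected, unless the polynomial has an infinite nest of satellite renormalizations. The proof combines a count of hyperbolic area with an estimate for the Green function of two neighbouring small Julia sets.
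\end{abstract}

\section{Statement of Main Results}

Let $f$ be a polynomial of degree $d\ge 2$ whose Julia set $J(f)$ is connected and whose periodic points are all repelling. It is an old problem to decide when $J(f)$ is locally connected, because in that case the landing pattern of the external rays gives a complete topological model of $f$. Yoccoz proved local connectivity for finitely renormalizable quadratic polynomials, see \cite{Mi}, and Kozlovski and van Strien \cite{KvS} proved it for finitely renormalizable polynomials of any degree. Examples of Douady and Hubbard show that an infinite sequence of satellite renormalizations can destroy it, see \cite{Mi,So}. Here we show that, in every degree, satellite renormalization is the only possible obstruction. We obtain this from complex bounds for primitive renormalizations with arbitrary combinatorics.

We begin with the terminology. A {\em small Julia set} of a polynomial or rational map $f$ is the filled Julia set $K$ of a polynomial-like restriction of an iterate of $f$, where the restriction has degree at least two and $K$ is connected, see \cite{DH}. Its {\em period} is the least $p\ge1$ with $f^p(K)=K$. The map $f^p$ then also has such a restriction, since an iterate of its external circle map is expanding. The {\em orbit} of $K$ is the union of $K,f(K),\dots,f^{p-1}(K)$. We call $K$ {\em primitive} if these $p$ sets are pairwise disjoint.

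\begin{definition}[Nests]
A {\em nest} is an infinite strictly decreasing sequence $K^1\supset K^2\supset\cdots$ of small Julia sets. It is a {\em primitive nest} if all its terms are primitive. It is a {\em satellite nest} if there is no primitive small Julia set $K$ with $K^m\subset K\subset K^1$ for some $m$.
\end{definition}

If two terms of a nest have the same period, then the smaller one has smaller degree. So the periods in a nest tend to infinity. A quadratic polynomial has a satellite nest precisely when it is infinitely renormalizable and only finitely many of its renormalizations are primitive, see \cite[Chapter 7]{McM}.

We say that two points of a connected polynomial Julia set are {\em separated} if they lie in different components of the complement of finitely many rational external rays and their landing points.

\begin{theorem}[Local connectivity]\label{thm:lc}
Let $f$ be a polynomial with connected Julia set and only repelling periodic points. If $f$ has no satellite nest, then
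\begin{enumerate}
\item any two distinct points of $J(f)$ are separated;
\item $J(f)$ is locally connected.
\end{enumerate}
\end{theorem}

The polynomial may have several infinitely renormalizable critical points, and others which are not. Satellite renormalizations are allowed, in arbitrary numbers and of arbitrary type, as long as primitive ones keep occurring. Kozlovski and van Strien ask in \cite[Section 2.2]{KvS} whether distinct critical points can always be placed in distinct puzzle pieces. The first assertion shows that they can for the maps above.

\begin{corollary}[Topological rigidity]
Let $f$ and $\tilde f$ be monic polynomials of the same degree, both as in Theorem~\ref{thm:lc}. If the same pairs of rational rays land together for $f$ and for $\tilde f$, then $f$ and $\tilde f$ are topologically conjugate on $\C$.
\end{corollary}
\begin{proof}
All rays land, and a rational ray lands only with rational rays. By the first assertion of the theorem, two irrational rays land together if and only if they are not separated by a pair of rational rays with a common landing point. So $f$ and $\tilde f$ identify the same angles, and the conjugacy given by B\"ottcher coordinates extends to a homeomorphism of $\C$.
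\end{proof}

The next theorem requires nothing of the periodic points or of the other critical points.

\begin{theorem}[Shrinking of primitive nests]\label{thm:shrink}
Let $K^1\supset K^2\supset\cdots$ be a primitive nest of a polynomial or rational map $f$. Then $\bigcap_n K^n$ is a point. More generally, if $W$ is a continuum and each $K^n$ contains some iterate of $W$, then $W$ is a point.
\end{theorem}

Both theorems rest on the following estimate, which is the main result of the paper.

\begin{theorem}[Uniform complex bounds]\label{thm:bounds}
For every $d\ge2$ there is $\mu(d)>0$ with the following property. Let $f$ be a polynomial of degree $d$, and let $K$ be a primitive small Julia set of period $p\ge2$ whose orbit contains all critical values of $f$. Then there are pairwise disjoint Jordan disks $V_0,\dots,V_{p-1}$ and polynomial-like maps $f^p\colon U_j\to V_j$, with filled Julia sets $f^j(K)$, such that
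$$\modu(V_j\setminus \overline{U_j})\ge\mu(d).$$
\end{theorem}

Note that $K$ may lie at any depth, below any number of primitive or satellite renormalizations. Along a primitive nest, the assumption on the critical values can always be arranged by straightening, see Section~\ref{sec:shrink}.

For real maps, complex bounds are known in great generality, see \cite{LvS,CST}. For complex quadratic polynomials they were obtained under combinatorial restrictions: by Lyubich \cite{Ly} for certain combinatorics of high type, by Kahn \cite{Ka} for bounded primitive type, by Kahn and Lyubich \cite{KL2,KL3,KL4} for decorations, molecules and elephant eyes, and by Kahn, Kapiamba and Lyubich \cite{KKL} for parabolically bounded primitive type. Dudko and Lyubich \cite{DL} treated all bounded types, including satellite ones. See \cite{Du} for a survey. In higher degree, bounded primitive type is the subject of Adams' thesis \cite{Ad}. We do not treat satellite nests, and we make no claim about quasi-conformal rigidity.

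\medskip
The idea behind Theorem~\ref{thm:bounds} is this. If the moduli are small, then a typical small Julia set faces a neighbour across a long narrow channel. Consider the circle map which $f^p$ induces on the ideal boundary of such a set. Because the small Julia sets are disjoint, no channel survives $3p$ iterates, and so the circle map keeps lengthening the wall of the channel. After a bounded number $k$ of periods the image of this wall covers the whole circle. On the other hand, let $G$ be the Green function of the two sets which bound the channel. The map $f^{kp}$ has only $O(k)$ critical values per small Julia set, and this implies that $G\circ f^{kp}$ is bounded on many crosscuts of a typical channel. Hence it is exponentially small between them. So the image of the wall misses the part of the circle which is exposed to infinity, a contradiction.

Working with annular covers and wide arcs in a nearly degenerate situation is Kahn's idea \cite{Ka}. Paying for critical values with hyperbolic area is in the spirit of Ye's proof of the no wandering domains theorem \cite{Ye}. The proof of Theorem~\ref{thm:bounds} uses neither puzzles nor the covering lemma of Kahn and Lyubich.

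In Sections~\ref{sec:shrink} and \ref{sec:lc} we derive the first two theorems from Theorem~\ref{thm:bounds}. Its proof occupies Sections~\ref{sec:windows}--\ref{sec:end}, which can be read independently.

\section{Shrinking of primitive nests (Theorem~\ref{thm:bounds} implies Theorem~\ref{thm:shrink})}\label{sec:shrink}

Let $p_n$ be the period of $K^n$. Since $K^n$ is primitive, $p_n$ divides $p_{n+1}$. After passing to a subsequence, the $p_n$ are strictly increasing and the orbits of all the $K^n$ contain the same critical points of $f$.

Let $g$ be a polynomial which is hybrid equivalent to $f^{p_1}$ near $K^1$, and let $d'$ be its degree. For $n\ge2$ the set $K^n$ corresponds to a primitive small Julia set of $g$. Denote its orbit by $\LL^n$. A critical value of $f^{p_1}$ on $K^1$ is an iterate of a critical point of $f$ in the orbit of $K^1$, and so it lies in the orbit of $K^n$. Hence $\LL^n$ contains all critical values of $g$, and Theorem~\ref{thm:bounds} applies to it.

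Suppose that $W$ is not a point. Replace it by an iterate in $K^1$ and transfer it to the plane of $g$. Let $m_n\ge0$ be minimal with $g^{m_n}(W)\subset\LL^n$, and let $C_n$ be the component of $g^{-m_n}(\LL^n)$ containing $W$. Each component of $\LL^n$ is a component of $g^{-m}(\LL^n)$ for every $m$. As $m_{n+1}\ge m_n$, it follows that $C_{n+1}\subset C_n$. It also follows that the sets $g^m(C_n)$, $m<m_n$, are disjoint from $\LL^n$ and so contain no critical value. Therefore $g^{m_n}$ has degree at most $d'$ on $C_n$.

Let $V^n$ be the disk around $g^{m_n}(C_n)$ given by Theorem~\ref{thm:bounds}, and let $\tilde V^n$ be the component of $g^{-m_n}(V^n)$ containing $C_n$. The annulus $V^n\setminus g^{m_n}(C_n)$ is disjoint from the postcritical set, so
$$\modu(\tilde V^n\setminus C_n)\ge \mu(d')/d'.$$
Since $\diam C_n\ge\diam W>0$, the disk $\tilde V^n$ contains the $\epsilon$-neighbourhood of $C_n$, for some $\epsilon>0$ independent of $n$. The compact sets $C_n$ decrease, so $C_{n-1}\subset\tilde V^n$ for large $n$. Thus $V^n$ contains $g^{m_n}(C_{n-1})$, which is a whole component of $\LL^{n-1}$ and contains at least two components of $\LL^n$. But $V^n$ meets only one of them. This contradiction proves Theorem~\ref{thm:shrink}.

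\section{Local connectivity (Theorem~\ref{thm:shrink} implies Theorem~\ref{thm:lc})}\label{sec:lc}

In this section $g$ is a polynomial with connected Julia set and only repelling periodic points. We count periodic points as preperiodic. We use the following two known results.

\begin{theorem}[Kiwi \cite{Ki}]\label{thm:kiwi}
A preperiodic point of $g$ is separated from every other point of $J(g)$. For any $z\in J(g)$, the set of points of $J(g)$ which are not separated from $z$ is a continuum. If all these continua are points, then $J(g)$ is locally connected.
\end{theorem}

\begin{theorem}[Kozlovski and van Strien \cite{KvS}, Qiu and Yin \cite{QY}]\label{thm:box}
Let $U$ and $V$ each be a finite union of Jordan disks with disjoint closures, with $\overline U\subset V$. Let $F\colon U\to V$ be holomorphic and map each component of $U$ properly onto a component of $V$. Assume that its periodic points are repelling and that no critical point lies in a periodic component of its non-escaping set. Then the non-escaping set is totally disconnected.
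\end{theorem}

The next proposition follows from these by the usual puzzle arguments. We include them because the map may be infinitely renormalizable.

\begin{proposition}\label{prop:land}
Let $W\subset J(g)$ be a non-degenerate continuum without preperiodic points. Then some iterate $W_n=g^n(W)$ lies in a small Julia set different from $J(g)$.
\end{proposition}

\begin{proof}
{\bf Step 1: the puzzle.} Each iterate $g^n$ has more fixed points than fixed rays. So one of its fixed points receives no ray fixed by $g^n$, and therefore receives at least two rays. Taking $n$ to be a multiple of the ray periods found so far, we see that there are infinitely many such cycles. Choose one, $O$, which is disjoint from the critical orbits.

The rays landing on $O$ cut the inside of an equipotential into open Jordan domains, the {\em pieces} of depth $0$. The components of their preimages under $g^j$ are the pieces of depth $j$. The boundary of a piece meets $J(g)$ only in finitely many preimages of $O$, its {\em vertices}. So each $W_n$ lies in one piece of every depth. An {\em end} is a decreasing sequence $(P_j)$ of pieces, one of each depth. It is a {\em limit end} if each $P_j$ contains $W_n$ for infinitely many $n$. The limit ends form a compact $g$-invariant set.

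\medskip
{\bf Step 2: no bounded degree.} Say that a domain $\Omega$ is {\em reached with bounded degree} if, for infinitely many $n$, we have $W_n\subset\Omega$ and the degree of $g^n$ on the component of $g^{-n}(\Omega)$ containing $W$ is bounded independently of $n$. We claim that no piece is reached with bounded degree.

First, if $\Omega$ is bounded and simply connected, then these sets $W_n$ cannot stay in a compact subset of $\Omega$. Otherwise the pullbacks of $\Omega$ would contain annuli of definite modulus around $W$, and hence a fixed neighbourhood of $W$. But such a neighbourhood contains escaping points.

So if a piece $P$ is reached with bounded degree, then a subsequence of the $W_n$ approaches a vertex $b$ of $P$. These continua contain no preperiodic points, so by Theorem~\ref{thm:kiwi} they shrink to $b$. Applying an iterate of $g$, we may assume that $P$ has depth $0$ and $b\in O$. Let $s$ be the period of the rays at $b$, and let $N$ be a small round disk in a linearizing coordinate for $g^s$ at $b$. Let $\Omega$ be the component of $P\cap N$ adjacent to $b$. It is simply connected, and the local inverse of $g^s$ maps it into itself.

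Take a small closed disk $N'\subset N$ around $b$, containing no other vertex of $P$, such that $P\cap N'$ and $g^s(P\cap N')$ lie in $\Omega$. Follow $W_n,W_{n+s},\dots$ for as long as these sets lie in $N'$, and let $W_{n'}$ be the last one. Then $\Omega$ is reached with bounded degree at the times $n'$. The sets $W_{n'}$ stay away from $b$, since otherwise a subsequence would shrink to $b$ and $W_{n'+s}$ would still lie in $N'$. So they stay in a compact subset of $\Omega$, which we have just excluded.

\medskip
{\bf Step 3: periodic limit ends.} Suppose that $(P_j)$ is a limit end of period $s$. Assume first that some $W_n$ lies in every $P_j$. By Step 2, all the maps $g^s\colon P_{j+s}\to P_j$ have degree at least two. The vertices are preimages of repelling points and are not precritical. So for large $j$ the standard thickening (see \cite{Mi}) turns this map into a polynomial-like map with filled Julia set $\bigcap\overline{P_j}$. This is the required small Julia set.

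Now assume that no $W_n$ lies in every $P_j$. Choose $j_0$ so that, for each of the $s$ ends in the cycle, all pieces of depth at least $j_0$ contain the same critical points. For $j>j_0$ let $n$ be the first time with $W_n\subset P_j$. The pullbacks of $P_j$ along $W,\dots,W_n$ are pairwise disjoint, so the degree is bounded independently of $j$. Let $m\ge j$ be maximal with $W_n\subset P_m$, and let $Q\ne P_{m+1}$ be the piece of depth $m+1$ containing $W_n$. Then $Q$ contains no critical point. Moreover $g(Q)\neq g(P_{m+1})$, because $g$ has the same degree on $P_m$ and on $P_{m+1}$. Repeating this, we find that $Q$ is mapped univalently onto a piece of depth $j_0+1$. Letting $j\to\infty$ contradicts Step 2.

\medskip
{\bf Step 4: the remaining case.} Suppose that no limit end is periodic. Then none is preperiodic. Only finitely many ends are attached to each vertex, so for a limit end the set $\bigcap\overline{P_j}$ contains no vertex.

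Fix $j$ so large that a critical point lies in a piece of depth $j$ of a limit end only if its own end is a limit end. By compactness there is $m$ with $\overline{P_{j+m}}\subset P_j$ for all limit ends. Let $V$ and $U$ be the unions of their pieces of depth $j$ and $j+m$ respectively. After shrinking the components of $V$ slightly, and those of $U$ accordingly, $g^m\colon U\to V$ satisfies the assumptions of Theorem~\ref{thm:box}. Indeed, a critical point in a periodic component would give a periodic limit end. But the non-escaping set contains $W_n$ for large $n$, a contradiction.
\end{proof}

Let us now prove Theorem~\ref{thm:lc}. Suppose that two distinct points of $J(f)$ are not separated. By Theorem~\ref{thm:kiwi}, they lie in a continuum $W$ without preperiodic points. By Proposition~\ref{prop:land}, an iterate of $W$ lies in a small Julia set $K^1$. Straighten $K^1$ and apply the proposition again. Continuing in this way, we obtain a nest $K^1\supset K^2\supset\cdots$ each term of which contains an iterate of $W$.

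No tail of this nest is a satellite nest. So for every $n$ there are $m$ and a primitive small Julia set $K$ with $K^m\subset K\subset K^n$. This gives a primitive nest each term of which contains an iterate of $W$, contradicting Theorem~\ref{thm:shrink}. The first assertion follows, and Theorem~\ref{thm:kiwi} gives the second.

\section{Funnels and windows}\label{sec:windows}

From now on $f$ and $K$ are as in Theorem~\ref{thm:bounds}. Write $K_j=f^j(K)$ for $j\in\Z/p\Z$, and put
$$\KK=\bigcup_jK_j,\qquad X=\C\setminus\KK.$$
Since $K$ is a component of $f^{-p}(K)$, each $K_j$ is a full continuum and a component of $f^{-1}(K_{j+1})$. The degree $D$ of $f^p$ on $K_j$ does not depend on $j$, and $2\le D\le 2^{d-1}$.

Hyperbolic metrics have curvature $-1$, and $\rho_Y$ denotes the hyperbolic density of a domain $Y$. Let $\gamma_j$ be the closed geodesic of $X$ surrounding $K_j$, let $\ell_j$ be its length, and put
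$$\ell=\max_j\ell_j.$$
Our aim is to bound $\ell$ in terms of $d$. The open annulus $\Phi_j$ between $K_j$ and $\gamma_j$ is called a {\em funnel}. The funnels have disjoint closures. Their complement in $X$ is the {\em core}, a surface with geodesic boundary and one cusp.

We use the strip $\Sigma=\{0<\im z<\pi\}$ as a model of the hyperbolic plane, and write $\Sigma^-=\{0<\im z<\pi/2\}$. Choose a universal covering $\Pi_j\colon\Sigma\to X$ with period $\ell_j$ which maps $\Sigma^-/\ell_j\Z$ conformally onto $\Phi_j$. The circle $T_j=\R/\ell_j\Z$ is then the ideal boundary of $X$ at $K_j$.

The preimage of $\bigcup\Phi_{j'}$ under $\Pi_j$ is a disjoint union of hyperbolic half-planes. One of them is $\Sigma^-$. Each of the others is attached to an interval $J+i\pi$ of the upper boundary. We denote this half-plane by $H_J$ and call $J$ a {\em window}. The windows are pairwise disjoint and are permuted by translation by $\ell_j$, so we also view them as intervals in $T_j$.

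A {\em bridge} is a path in $X$ whose endpoints lie in the closed funnels. Homotopies of bridges keep the endpoints in the closed funnels. A bridge is {\em essential} if it is not homotopic to a constant path. An essential class contains a unique shortest path, a geodesic perpendicular to the boundary of the core at both ends, which we call an {\em arc}. An arc of length $a$ determines one window at each end, and every window arises in this way. Both windows have length $2\log\coth(a/2)$, see \cite{Bas}. We call this number the {\em width} of the arc.

The next lemma is a form of the thin-thick decomposition, compare \cite{Ka}.

\begin{lemma}\label{lem:arcs}
\begin{enumerate}
\item At most $3(p-1)$ arcs have width at least $2$.
\item There is a system of at most $3(p-1)$ arcs such that every point of $\bigsqcup T_j$ lies within distance $1$ of one of their windows.
\end{enumerate}
\end{lemma}
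\begin{proof}
The core has Euler characteristic $1-p$. So it contains at most $3(p-1)$ disjoint simple essential bridges which are pairwise non-homotopic.

An arc of width at least $2$ gives a primitive closed geodesic of length less than $2\operatorname{arcsinh}1$ in the double of the core. By the collar lemma \cite[Chapter 4]{Bu}, such geodesics are simple and disjoint. This proves (1).

For (2) we use the spine of the core, as in \cite{BE}. Divide the universal cover of the core into cells according to the nearest boundary geodesic. The cells are convex, and two of them share at most one edge, which lies on the bisector of the two geodesics. From an interior point of each edge drop the perpendiculars to these two geodesics, making the choices equivariantly. This gives disjoint simple essential bridges in $X$ which are pairwise non-homotopic. Take the corresponding arcs.

The inward normal at a point of $\gamma_j$ leaves its cell through an edge, unless it is one of the countably many normals which run into the cusp. If the arc of this edge has length $a$, then the point lies in the orthogonal projection of the bisector. This projection is an interval with the same centre as the window and with half-length $\log\coth(a/4)\le\log\coth(a/2)+\log2$. This proves (2).
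\end{proof}

Let $J$ be a window of $T_j$ whose arc ends on $\gamma_{j'}$; possibly $j'=j$. There is an automorphism $\tau$ of $\Sigma$ with $\Pi_{j'}\circ\tau=\Pi_j$ and $\tau(H_J)=\Sigma^-$.

\begin{lemma}\label{lem:box}
There is a universal constant $w\ge100$ such that, if $x\in J$ has distance at least $w$ from the endpoints of $J$, then
\begin{enumerate}
\item $|\tau'(z)+1|\le1/10$ for all $z\in\overline\Sigma$ with $|\re z-x|\le30$;
\item $\Pi_j$ is injective on the box $R_x=\{z\in\Sigma:|\re z-x|<10\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $J=(a,b)$, then $e^{\tau(z)}$ is a constant multiple of $(e^z+e^b)/(e^z+e^a)$. Hence
$$\tau'(z)=\frac{e^z}{e^z+e^b}-\frac{e^z}{e^z+e^a},$$
which gives (1).

Let $\theta$ be a deck transformation of $\Pi_j$ with $\theta(R_x)\cap R_x\ne\emptyset$. If $w$ is large, the ideal boundaries of $\Sigma^-$ and $H_J$ together have harmonic measure more than $1/2$ at each point of $R_x$. So the pairs $\{\Sigma^-,H_J\}$ and $\{\theta\Sigma^-,\theta H_J\}$ have a common member.

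If $\theta\Sigma^-=\Sigma^-$, then $\theta$ is a translation by a multiple of $\ell_j\ge2w$, and so $\theta$ is the identity. If $\theta H_J=H_J$, the same argument applies to $\tau\theta\tau^{-1}$. If $\theta H_J=\Sigma^-$, then (1) applies to $\theta$ and shows that $\theta(R_x)$ lies below the window of $\theta\Sigma^-$. This window therefore meets $J$, so $\theta$ exchanges $\Sigma^-$ and $H_J$. It then fixes the midpoint of their common perpendicular, which is impossible. The last case is reduced to this one by considering $\theta^{-1}$.
\end{proof}

We call a point $x$ as in this lemma {\em deep}. By Lemma~\ref{lem:arcs},
\begin{equation}\label{eq:deep}
\text{the points of $\textstyle\bigsqcup T_j$ which are not deep have total length at most } 12(w+1)p.
\end{equation}
For deep $x$ define the {\em opposite point} $x^*=\tau(x+i\pi)\in T_{j'}$. It lies in the window at the other end of the arc. So $x\mapsto x^*$ is injective on the set of deep points, and its derivative has modulus at least $9/10$.

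\section{Pullback lemmas}\label{sec:pullback}

Put $X^n=f^{-n}(X)\subset X$. All critical values lie in $\KK$, so $f^n\colon X^n\to X$ is a covering. Comparing Euler characteristics shows that $X^1\ne X$. Let $\Phi^n_j$ be the component of $f^{-n}(\Phi_{j+n})$ which surrounds $K_j$.

\begin{lemma}[The circle maps]\label{lem:psi}
Let $m$ be the degree of $f^n$ on $K_j$. There is a holomorphic map $\psi\colon\Sigma\to\Sigma$ with
$$f^n\circ\Pi_j\circ\psi=\Pi_{j+n},\qquad \Pi_j\psi(\Sigma^-)=\Phi^n_j,\qquad\psi(z+m\ell_{j+n})=\psi(z)+\ell_j.$$
It extends analytically to $\R$, where it is real and $0<\psi'\le1$. Moreover $\im\psi(z)\le\im z$, so that $\Phi^n_j\subset\Phi_j$. For $\xi\in\R$ and $0<t\le\pi/4$,
\begin{equation}\label{eq:koebe}
|\psi(\xi+it)-\psi(\xi)|\le\tfrac{11}{10}t,\quad
|\psi'(\xi+it)|\ge\tfrac1{10}\psi'(\xi),\quad
\im\psi(\xi+it)\ge\tfrac{t}{40}\psi'(\xi).
\end{equation}
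\end{lemma}
\begin{proof}
Lift $\Pi_{j+n}$ through $f^n$ to a map $\Sigma\to X^n$ which sends $\Sigma^-/m\ell_{j+n}\Z$ conformally onto $\Phi_j^n$. Then lift this map through $\Pi_j$, in such a way that points near $\R$ are sent near $\R$. The resulting map $\psi$ is univalent on $\Sigma^-$. By reflection it extends to a self-map of $\{|\im z|<\pi\}$ which preserves $\R$ and is univalent on $\{|\im z|<\pi/2\}$.

The hyperbolic density of the doubled strip is $1/(2\cos(\im z/2))$. So the Schwarz lemma gives $\psi'\le1$ on $\R$, the bound on $\im\psi$, and the first inequality in (\ref{eq:koebe}). The second follows from Koebe's distortion theorem. The third follows from the second and the $1/4$-theorem, applied on the disk of radius $t$ about $\xi+it$.
\end{proof}

In particular $\ell_j\le m\ell_{j+n}$, and therefore
\begin{equation}\label{eq:comparable}
\ell/D\le\ell_j\le\ell\quad\text{for all }j.
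\end{equation}
For $n=p$, the inverse of $\psi|_\R$ defines a covering
$$h_j\colon T_j\to T_j\quad\text{of degree $D$, with }h_j'\ge1.$$
For $n=kp$ we obtain $h_j^k$ in the same way.

\begin{lemma}[Wide arcs do not survive]\label{lem:survive}
Let $\beta\subset X^{3p}$ be an essential bridge whose endpoints lie in $\bigcup_j\Phi^{3p}_j$. Then $f^{3p}(\beta)$ is not homotopic to an arc of width at least $2$.
\end{lemma}
\begin{proof}
For $0\le n\le3p$ the path $\beta_n=f^n(\beta)$ is a bridge. Let $a_n$ be the least length in its homotopy class, so that $a_0>0$. For $n<3p$ the endpoints of $\beta_n$ lie in $\bigcup\Phi^1_j\subset\bigcup\Phi_j$. Hence a homotopy from $\beta_{n+1}$ to a shortest path lifts under $f$ to a homotopy of bridges starting at $\beta_n$. The final path has length $a_{n+1}$ in $X^1$, and the inclusion $X^1\to X$ is a strict contraction. By induction,
$$0<a_0<a_1<\dots<a_{3p}.$$
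If the last of these $3p+1$ distinct arcs had width at least $2$, then all of them would. This contradicts Lemma~\ref{lem:arcs}.
\end{proof}

\begin{proposition}[Definite expansion]\label{prop:expand}
For every $\delta>0$ there are $c>0$ and $\ell_0$, depending only on $\delta$ and $d$, such that if $\ell\ge\ell_0$ then the sets $Z_j=\{x\in T_j:(h_j^3)'(x)<1+c\}$ satisfy
$$\sum_j|Z_j|\le\delta p\ell.$$
\end{proposition}
\begin{proof}
Put $Q=4D^3/\delta$. Discard the points $x\in T_j$ such that $x$ or $h_j^3(x)$ is not deep. By (\ref{eq:deep}) and $h_j'\ge1$, they have total length at most $12(1+D^3)(w+1)p$. This is at most $\delta p\ell/2$ when $\ell$ is large. Discard also the deep points $x$ with $(h_{j'}^3)'(x^*)>Q$. Since $(h_{j'}^3)'$ has integral $D^3\ell_{j'}$, these have total length at most $2D^3p\ell/Q=\delta p\ell/2$. We show that, if $c$ is small in terms of $Q$, then no remaining point $x$ lies in $Z_j$.

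Suppose that it does. Let $J\ni x$ be its window, and let $\tau$ and $j'$ be as in Lemma~\ref{lem:box}. Let $\psi$ and $\psi^*$ be the maps of Lemma~\ref{lem:psi} for $f^{3p}$ at $K_j$ and at $K_{j'}$. Define $\xi,\xi^*\in\R$ by $\psi(\xi)=x$ and $\psi^*(\xi^*)=x^*$, and put
$$z^*=\tau^{-1}\psi^*(\xi^*+i/4)\in H_J.$$
Then $\Pi_j(z^*)\in\Phi_{j'}^{3p}$. By (\ref{eq:koebe}) and Lemma~\ref{lem:box},
$$|z^*-(x+i\pi)|\le\tfrac12,\qquad \pi-\im z^*\ge\frac1{200Q}.$$
So $z^*-x$ lies in a compact subset of $\Sigma$ which depends only on $Q$.

We have $\psi'(\xi)>1/(1+c)$. By normality and the equality case of the Schwarz lemma, $z\mapsto\psi(\xi+z)-x$ is as close to the identity as we like on any given compact set, provided $c$ is small. By Rouch\'e's theorem there is therefore $\zeta^*\in\Sigma$ with
$$\psi(\zeta^*)=z^*,\qquad|\zeta^*-(\xi+i\pi)|\le1.$$
The point $\xi$ represents $h_j^3(x)$, so it is deep in some window $J'$. By Lemma~\ref{lem:box}, $\zeta^*\in H_{J'}$.

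Let $s$ be the segment from $\xi+i/4$ to $\zeta^*$, and let $\beta=\Pi_j\psi(s)$. This path lies in $X^{3p}$ and joins $\Phi_j^{3p}$ to $\Phi_{j'}^{3p}$. It is essential, because $\psi(s)$ joins $\Sigma^-$ to $H_J$. But $f^{3p}(\beta)=\Pi_j(s)$ is homotopic to the arc of $J'$, whose width is at least $2w$. This contradicts Lemma~\ref{lem:survive}.
\end{proof}

\section{The Green function of two small Julia sets}\label{sec:green}

In this section we use in an essential way that $f$ is a polynomial. Fix $k\ge1$. Let $S\subset\KK$ consist of the critical values of $f^{kp}$ together with, for each $j$, two points realizing the diameter of $K_j$. Then $\#S\le(dk+2)p$. For $\xi\in T_j$ put
$$\sigma_j(\xi)=\rho_{\C\setminus S}\bigl(\Pi_j(\xi+i\pi/4)\bigr)\,\bigl|\Pi_j'(\xi+i\pi/4)\bigr|.$$
This function measures how much the critical values are felt at $\xi$. The point of the next lemma is that the bound does not involve $\ell$.

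\begin{lemma}[Area count]\label{lem:area}
$\displaystyle\sum_j\int_{T_j}\sigma_j^2\le6(dk+2)p$.
\end{lemma}
\begin{proof}
The function $(\rho_{\C\setminus S}\circ\Pi_j)^2|\Pi_j'|^2$ is subharmonic. Apply the mean value inequality on the disk of radius $\pi/4$ about $\xi+i\pi/4$ and integrate over $\xi$. We find that $\int_{T_j}\sigma_j^2$ is at most $8/\pi^2$ times the area of $\Phi_j$ in the hyperbolic metric of $\C\setminus S$. The funnels are disjoint, and by Gauss--Bonnet the total area of $\C\setminus S$ is $2\pi(\#S-1)$.
\end{proof}

\begin{proposition}[A long window does not cover the circle]\label{prop:green}
Given $d$, $k$ and $M$, the following holds when $\ell$ is large enough. Let $J\subset T_j$ be a window with $|J|\ge\ell/(24D)$, whose arc ends on $\gamma_{j'}$, and let $A=K_j\cup K_{j'}$. Assume that
\begin{enumerate}
\item $K_j$ carries at least half of the harmonic measure of $A$ seen from $\infty$;
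\item $\int_{T_j}\sigma_j^2\le M$.
\end{enumerate}
Then the middle seventh $I$ of $J$ satisfies $\int_I(h_j^k)'<\ell_j$.
\end{proposition}

\begin{proof}
Write $\Pi=\Pi_j$ and $F=f^{kp}$. Let $\psi$ be the map of Lemma~\ref{lem:psi}, so that $F\circ\Pi\circ\psi=\Pi$. Let $G$ be the Green function of $A$ with pole at $\infty$, extended by zero on $A$. It is continuous and subharmonic on $\C$. After an affine conjugacy we have $0\in A$ and $\diam A=1$. The letter $C$ will denote universal constants.

\medskip
{\bf Step 1: an exposed point.} The function $v=G\circ\Pi$ is positive, harmonic and $\ell_j$-periodic on $\Sigma$, and it vanishes on $\R$. The flux of $G$ around $K_j$ is $2\pi\omega$, where $\omega\in[1/2,1]$ is the harmonic measure of $K_j$. Therefore
$$\int_0^{\ell_j}v(\xi+i\pi/4)\,d\xi=\frac{\pi^2\omega}{2}.$$
Together with Harnack's inequality this gives
\begin{equation}\label{eq:exposed}
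\frac{\pi^2}{4\ell}\le\max_\xi v(\xi+i\pi/4)\le C.
\end{equation}

\medskip
{\bf Step 2: a disk $B$.} By Lemma~\ref{lem:box}, the vertical segments of a box $R_x$ project to a family of paths of modulus $20/\pi$ joining $K_j$ to $K_{j'}$. So if $j\ne j'$, these sets are not separated by an annulus of large modulus. In all cases, one of them has diameter at least $1/C$. Hence $A$ has capacity between $1/C$ and $1$, and
$$|G(z)-\log(1+|z|)|\le C\quad\text{on }\C.$$
By (\ref{eq:exposed}), every point $y=\Pi(\xi+i\pi/4)$ satisfies $|y|\le C$.

A universal covering $(\D,0)\to(\C\setminus S,y)$ omits two points of $A$ at distance at least $1/C$. By Schottky's theorem it maps $\{|z|<1/2\}$ into a round disk $B$ about $0$ of universal radius. Thus
\begin{equation}\label{eq:B}
\rho_{B\setminus S}(y)\le2\rho_{\C\setminus S}(y)\ \text{ for all such }y,\qquad G\le C\ \text{ on }B.
\end{equation}

\medskip
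{\bf Step 3: a length--area estimate.} Put $Q=336D^{k+1}$. Let $x$ be deep, and let $z_0\in\Sigma$ satisfy $|z_0-x|\le1$ and $\im z_0\ge\pi/(160Q)$. We claim that there is $\Lambda=\Lambda(Q)$ such that, for some $x'\in[x-1,x+1]$,
\begin{equation}\label{eq:segment}
|\Pi(x'+it)-\Pi(z_0)|\le\Lambda|\Pi'(z_0)|\quad\text{for all }0<t<\pi.
\end{equation}
Indeed, $\phi=(\Pi-\Pi(z_0))/\Pi'(z_0)$ is univalent on $R_x$. By Koebe's theorem, $|\phi|\le\Lambda_0(Q)$ on $[x-1,x+1]+i\pi/2$. The vertical segments over $[x-1,x+1]$ form a family of modulus $2/\pi$. If (\ref{eq:segment}) failed for all of them, their images would cross the annulus $\Lambda_0<|z|<\Lambda$, and we would have $2/\pi\le2\pi/\log(\Lambda/\Lambda_0)$. So $\Lambda=e^{10}\Lambda_0$ has the required property.

\medskip
{\bf Step 4: two crosscuts which $F$ maps into $B$.} Divide $J$ into seven equal consecutive intervals $J_1,\dots,J_7$, so that $I=J_4$. Each has length at least $\ell/(168D)$. For large $\ell$, all points of $J_2$ are deep. Put $\epsilon=1/(80Q\Lambda)$.

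The set where $(h_j^k)'>Q$ has length at most $D^k\ell/Q\le|J_2|/2$. Since $h_j^k$ has degree $D^k$ and derivative at least $1$, the set where $\sigma_j\circ h_j^k>\epsilon$ has length at most $D^kM/\epsilon^2$. This bound is independent of $\ell$. So for large $\ell$ there is $x=\psi(\xi)\in J_2$ with
$$\psi'(\xi)\ge1/Q,\qquad\sigma_j(\xi)\le\epsilon.$$

Put $\zeta=\xi+i\pi/4$ and $z_0=\psi(\zeta)$. By (\ref{eq:koebe}), $z_0$ is as in Step 3, and $|\psi'(\zeta)|\ge1/(10Q)$. Let $\tilde B$ be the component of $F^{-1}(B)$ containing $\Pi(z_0)$. The map $F\colon\tilde B\setminus F^{-1}(S)\to B\setminus S$ is a covering. So the Schwarz lemma and (\ref{eq:B}) give
$$\rho_{\tilde B}(\Pi(z_0))\,|\Pi'(z_0)|\,|\psi'(\zeta)|\le\rho_{B\setminus S}(\Pi(\zeta))\,|\Pi'(\zeta)|\le2\sigma_j(\xi)\le2\epsilon.$$
Because $F$ is a polynomial, $\tilde B$ is simply connected. By the $1/4$-theorem it contains the disk about $\Pi(z_0)$ of radius
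$$\frac1{2\rho_{\tilde B}(\Pi(z_0))}\ge\frac{|\Pi'(z_0)|}{40Q\epsilon}=2\Lambda|\Pi'(z_0)|.$$
By (\ref{eq:segment}) there is $x_1$, within distance $1$ of $J_2$, such that $F\circ\Pi$ maps the whole vertical segment over $x_1$ into $B$. In the same way we find such a point $x_2$ within distance $1$ of $J_6$.

\medskip
{\bf Step 5: the maximum principle.} Consider the subharmonic function
$$u=G\circ F\circ\Pi$$
on the rectangle $\{x_1\le\re z\le x_2\}\cap\Sigma$. As $z$ tends to the lower or the upper side, $\Pi(z)$ tends to $K_j$ or to $K_{j'}$. Both sets are invariant under $F$, so $u(z)\to0$. On the two vertical sides $u\le C$, by Step 4 and (\ref{eq:B}). The harmonic measure of the vertical sides, seen from a point at distance at least $t$ from both, is at most $Ce^{-t}$. Hence
\begin{equation}\label{eq:small}
u(z)\le Ce^{-\ell/(168D)}\quad\text{whenever $\re z$ is within distance $1$ of $I$.}
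\end{equation}

Suppose that $\int_I(h_j^k)'\ge\ell_j$. Then the interval $\psi^{-1}(I)\subset\R$ contains a whole period, and so it contains a point $\xi$ at which the maximum in (\ref{eq:exposed}) is attained. The point $z=\psi(\xi+i\pi/4)$ is within distance $1$ of $I$, and
$$u(z)=v(\xi+i\pi/4)\ge\frac{\pi^2}{4\ell}.$$
For large $\ell$ this contradicts (\ref{eq:small}).
\end{proof}

\section{Complex bounds (Proof of Theorem~\ref{thm:bounds})}\label{sec:end}

\begin{proposition}[Bounded lengths]\label{prop:length}
There is a constant $L$, depending only on $d$, such that $\ell\le L$.
\end{proposition}

\begin{proof}
{\bf Step 1: the constants.} Put $\kappa=1/(168D)$ and $\delta=\kappa/(800D^2)$. Let $c$ be given by Proposition~\ref{prop:expand}. Choose an integer $m>2/(c\kappa)$, and put $k=3m$ and $M=2400D^2(dk+2)$. Since $D\le2^{d-1}$, all these numbers are controlled by $d$. We assume that $\ell$ is large in terms of them and derive a contradiction.

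\medskip
{\bf Step 2: most indices are good.} Call $j$ {\em good} if
$$|Z_j|\le\kappa\ell/2\qquad\text{and}\qquad\int_{T_j}\sigma_j^2\le M.$$
By Proposition~\ref{prop:expand} and Lemma~\ref{lem:area}, each condition fails for at most $p/(400D^2)$ indices. So at most $p/(200D^2)$ indices are not good.

\medskip
{\bf Step 3: a wide arc with good ends.} Call an arc {\em wide} if its width is at least $\ell/(24D)$. Consider the system in Lemma~\ref{lem:arcs}(2). The $1$-neighbourhoods of its windows cover $\bigsqcup T_j$, which by (\ref{eq:comparable}) has length at least $p\ell/D$. The arcs which are not wide account for at most
$$6p\Bigl(\frac{\ell}{24D}+2\Bigr)\le\frac{p\ell}{2D}$$
of this length. Each wide arc accounts for at most $2(\ell+2)\le4\ell$. So there are at least $p/(8D)$ wide arcs.

Windows are disjoint, so at most $24D$ wide arcs have an end on a given $\gamma_j$. Since $24D\cdot p/(200D^2)<p/(8D)$, some wide arc joins $\gamma_j$ to $\gamma_{j'}$ with both $j$ and $j'$ good. Exchanging its ends if necessary, we may assume that $K_j$ carries at least half of the harmonic measure of $K_j\cup K_{j'}$.

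\medskip
{\bf Step 4: the contradiction.} Let $I\subset T_j$ be the middle seventh of the window of this arc, so that $|I|\ge\kappa\ell$. By Proposition~\ref{prop:green}, $h_j^{3m}$ is injective on $I$. Put $I_n=h_j^{3n}(I)$ for $0\le n\le m$. Since $h_j'\ge1$ we have $|I_n|\ge\kappa\ell$, and for $n<m$
$$|I_{n+1}|=\int_{I_n}(h_j^3)'\ge|I_n|+c\,(|I_n|-|Z_j|)\ge|I_n|+\frac{c\kappa\ell}2.$$
Hence $|I_m|\ge mc\kappa\ell/2>\ell$. This is impossible, since $I_m\subset T_j$.
\end{proof}

It remains to construct the polynomial-like maps. Let $\psi$ be the map of Lemma~\ref{lem:psi} for $f^p$ at $K_j$. The mean of $\psi'$ over any interval of length $D\ell_j\le DL$ is $1/D\le1/2$. By normality and the equality case of the Schwarz lemma, there is therefore $c_1=c_1(d)>0$ with $\psi'\le1-2c_1$ on $\R$. By Koebe's theorem $\psi''$ is universally bounded on $\{|\im z|\le1\}$. So there is $\eta=\eta(d)\in(0,1)$ with
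$$\im\psi(z)\le(1-c_1)\im z\quad\text{for }0<\im z\le\eta.$$
Put
$$V_j=K_j\cup\Pi_j(\{0<\im z<\eta\}),\qquad U_j=K_j\cup\Pi_j\psi(\{0<\im z<\eta\}).$$
The disks $V_j$ are pairwise disjoint, because the funnels are. The map $f^p\colon U_j\to V_j$ is polynomial-like of degree $D$. Every point of $U_j\setminus K_j$ escapes, so its filled Julia set is $K_j$. Finally,
$$\modu(V_j\setminus\overline{U_j})\ge\frac{c_1\eta}{\ell_j}\ge\frac{c_1\eta}{L}.$$
This proves Theorem~\ref{thm:bounds}, and with it Theorems~\ref{thm:lc} and \ref{thm:shrink}.

\end{document}
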